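# How fast do waves decay outside small convex scatterers that eclipse one another?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ikawa's theorem on exponential local energy decay outside several strictly convex bodies in $\mathbb R^3$ requires that no body meet the convex hull of two others. We remove this no-eclipse condition for bodies that are small compared with their mutual distances. Any alignment is allowed, and trapped rays may graze the obstacles infinitely often. For sound-soft obstacles of size $\varepsilon$ in a configuration of diameter $D$, we show that the optimal decay rate is $D^{-1}\log(1/\varepsilon)+O(1)$.

## 1. Introduction and problem setting

### 1.1. Introduction

Two convex obstacles already trap a ray, and trapping rules out uniform local energy decay without a loss of derivatives [Ra]. Ikawa proved that in $\mathbb R^3$ regular solutions nevertheless decay exponentially, first for two strictly convex bodies [I1] and then for several [I2]. The second result has two hypotheses. One is a summability (pressure) condition on the periodic rays, which holds when the bodies are far apart. The other is the *no-eclipse condition*: no body meets the convex hull of two others. It excludes three balls in a row, or a piece of a lattice, however small the balls are.

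Later work has relaxed the first hypothesis and kept the second. Petkov and Stoyanov [PS] went beyond the strip given by the pressure, and Vacossin [Va] removed the pressure condition in the plane. Both assume that there is no eclipse. So do the reduction to quantum maps in [NSZ] and Stoyanov's study of the resonances of small convex bodies [St]. The analyses of multiple scattering iterations in [ABER, BE] make analogous assumptions.

Lafontaine [La] expects the condition to be technical as long as no periodic ray is tangent to an obstacle, and warns that in the tangent case it may be more than technical. In that case the billiard flow is not differentiable on the trapped set, and a trapped wave is diffracted at every period. For such obstacles in $\mathbb R^3$, we know of no decay estimate better than Burq's general logarithmic one [B1].

We prove exponential decay without the no-eclipse condition for small obstacles, and we determine the rate up to a bounded term. We have not found this last statement, which covers all frequencies at once, in the literature even for configurations without eclipse.

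Our starting point is the paper of Kachanovska and Savchuk [KS] on a single star-shaped obstacle of size $\varepsilon$. Their Krein-like formula involves only the free resolvent and the obstacle resolvent cut off at scale $\varepsilon$ on both sides. By scaling, it gives uniform bounds in a strip of width $c/\varepsilon$, into which they move the Laplace contour. Several obstacles have no such strip, but every term of their multiple scattering series does. We use it to reduce the problem to real frequencies, where diffraction can be estimated.

### 1.2. Problem setting

Let $N\ge2$, and let $\Omega_1,\dots,\Omega_N$ be open convex sets with closures in the unit ball $B_1\subset\mathbb R^3$. Their boundaries are $C^\infty$ and have positive Gaussian curvature. Fix $d_*\in(0,1]$ and take any points $\mathbf c_j\in \overline{B_1}$ with
$$d_*\le|\mathbf c_i-\mathbf c_j|\le 1\quad(i\ne j),\qquad D:=\max_{i,j}|\mathbf c_i-\mathbf c_j|.$$
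Let $\Omega^{\varepsilon,c}$ be the exterior of $\bigcup_j(\mathbf c_j+\varepsilon\Omega_j)$, and $\Gamma^\varepsilon$ its boundary.

The centres may depend on $\varepsilon$. For example, balls of radius $\varepsilon/2$ centred at $(0,0,0)$, $(1,0,0)$ and $(1/2,\varepsilon/2,0)$ are allowed. The periodic ray between the first two is tangent to the third.

We consider
$$\partial_t^2u-\Delta u=0\ \text{ in }\Omega^{\varepsilon,c},\qquad u|_{\Gamma^\varepsilon}=0,\qquad (u,\partial_tu)|_{t=0}=\boldsymbol u_0 .$$
Let $\mathbb B=\begin{pmatrix}0&1\\ \Delta&0\end{pmatrix}$ be the generator on $V=H^1_0\times L^2$. The local energy is
$$E_R(t)=\frac12\int_{B_R\cap\Omega^{\varepsilon,c}}\big(|\nabla u|^2+|\partial_tu|^2\big)\,dx .$$
The Dirichlet resolvent $\mathcal R^\varepsilon(s)=(s^2-\Delta)^{-1}$, $\Re s>0$, continues meromorphically to $\mathbb C$ as a map $L^2_{\rm comp}\to L^2_{\rm loc}$ [DZ, Theorem 4.4]. Its poles are the *resonances*.

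### 1.3. Questions studied in the paper

**Question 1. Does $E_R(t)$ decay exponentially for small $\varepsilon$, whatever the positions of the obstacles?**

Theorem 1 in Section 2 shows that it does.

**Question 2. What is the best rate?**

Theorem 2 in Section 3 shows that the rate in Theorem 1 is optimal up to a bounded term. The diffraction estimate behind Theorem 1 is proved in Appendix A.

## 2. Local energy decay estimates

**Theorem 1.** *There are $C_0,\varepsilon_0>0$, depending only on $\Omega_1,\dots,\Omega_N$ and $d_*$, such that the following holds for $0<\varepsilon<\varepsilon_0$, $R\geq2$ and*
$$\gamma_\varepsilon:=\frac1D\log\frac1{C_0\varepsilon}.$$

*(a) There is no resonance in $\{\Re s\ge-\gamma_\varepsilon\}$, and in this half-plane*
$$\|1_{B_R}\mathcal R^\varepsilon(s)1_{B_R}\|_{L^2\to L^2}\le C_R\,\varepsilon^{-A_R}(1+|s|)^6 .$$

*(b) If $\boldsymbol u_0$ belongs to the domain of $\mathbb B^{10}$ and is supported in $B_R$, then*
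$$E_R(t)^{1/2}\le C_R\,\varepsilon^{-A_R}e^{-\gamma_\varepsilon t}\,\|(1-\mathbb B)^{10}\boldsymbol u_0\|_V,\qquad t\ge0 .$$

*The constants $C_R,A_R$ are independent of $\varepsilon$ and of the centres.*

Since $e^{-\gamma_\varepsilon t}=(C_0\varepsilon)^{t/D}$, the amplitude drops by a factor of order $\varepsilon$ in the time needed to cross the configuration. The mechanism is as follows. A change of direction at an obstacle costs a factor $\varepsilon$. Grazing an obstacle need not cost a small factor, but a wave cannot travel farther than about $D$ without turning or leaving. The difficulty is to show that repeated diffraction does not refocus what the reflections have dispersed.

**Remark 1.** The number of derivatives is not essential. Suppose that $\boldsymbol u_0$ is only in the domain of $\mathbb B$, and mollify $u$ in time at scale $h$. The error is $O(h)$ in the energy norm at all times, and the norm in (b) becomes $O(h^{-9})$. Taking $h=e^{-\gamma_\varepsilon t/10}$ gives decay at the rate $\gamma_\varepsilon/10$.

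### 2.1. Strategy of the proof and notation

We dilate by $L=1/\varepsilon$, which is always assumed large, and put
$$a_j=L\mathbf c_j,\qquad K_j=a_j+\Omega_j,\qquad\Gamma_j=\partial K_j,\qquad\mathbf B_j=B_4(a_j),\qquad k=i\varepsilon s .$$
Let $R(k)$, $R_j(k)$ and $R_0(k)$ be the resolvents $(-\Delta-k^2)^{-1}$ outside all the $K_j$, outside $K_j$ alone, and in $\mathbb R^3$. Each is continued from $\Im k>0$. The dilation conjugates $\mathcal R^\varepsilon(s)$ to $\varepsilon^2R(k)$.

We write $\nu$ for the outer normal of $K_j$, $P_\omega$ for the orthogonal projection onto $\omega^\perp$, and $\langle x\rangle=1+|x|$. Constants, including those in $\lesssim$ and $\approx$, never depend on $L$, $k$, the centres, or the itineraries defined next.

An *itinerary* is a sequence $J=(j_0,\dots,j_{n+1})$ with $j_m\ne j_{m+1}$. Its *legs* are the vectors $\mathbf c_{j_{m+1}}-\mathbf c_{j_m}=d_me_m$, where $|e_m|=1$ and $0\le m\le n$. Its *vertices* are $m=1,\dots,n$. Set
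$$\theta_m=|e_m-e_{m-1}|,\qquad\Lambda_J=\sum_{m=0}^nd_m,\qquad\Pi_J=\prod_{m=1}^n(1+L\theta_m)^{-1}.$$
A vertex is *turning* if $\theta_m\ge1/N$.

We first expand the resolvent over itineraries. We then show that at real frequencies the term $J$ is at most $C^n\Pi_J$, up to a fixed power of $L\langle k\rangle$. Finally we transfer this bound to complex frequencies. The rate comes from the following lemma.

**Lemma 1.** *Among any $N-1$ consecutive vertices at least one is turning. Moreover $L^{\Lambda_J/D}\,\Pi_J\le LN^n$.*

*Proof.* Cut $J$ into runs at the turning vertices. If a run contained $N$ consecutive legs, their directions would all be at distance less than $1$ from the first one. They would all advance in that direction and so visit $N+1$ distinct centres, which is impossible.

Let $\Theta<1$ be the sum of the $\theta_m$ inside a run. The scalar product of any direction in the run with the first is at least $1-\Theta^2/2\ge(1+\Theta)^{-1}$. Thus the run has length at most $D(1+\Theta)$, and $\Lambda_J/D\le1+\sum_mx_m$ with $x_m=\min(1,N\theta_m)$. By convexity, $L^{x_m}\le1+Lx_m\le N(1+L\theta_m)$. ∎

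### 2.2. A Krein-like formula for $N$ obstacles

Each $K_j$ is non-trapping. Hence there is $\kappa\in(0,1]$ such that the cut-off resolvents of the $K_j$ are holomorphic on $|\Im k|\le\kappa$ and satisfy
$$\|R_j(k)\|_{L^2(\mathbf B_j\setminus K_j)\to H^l(\mathbf B_j\setminus K_j)}\lesssim\langle k\rangle^{l-1},\qquad l=0,1, \tag{1}$$
there; see [DZ, Theorems 4.19 and 4.43] and [KS, §2.3.3].

Take translates $\chi_j\in C_c^\infty(B_2(a_j))$ and $\tilde\chi_j\in C_c^\infty(\mathbf B_j)$ of fixed functions, equal to $1$ on $B_1(a_j)$ and $B_3(a_j)$ respectively. Define
$$T_j=-[\Delta,\tilde\chi_j]R_j[\Delta,\chi_j],\qquad G_{ji}=1_{\mathbf B_j}R_01_{\mathbf B_i},\qquad(\mathbb M\varphi)_j=\sum_{i\ne j}T_jG_{ji}\varphi_i .$$
The operator $\mathbb M$ acts on $\bigoplus_jL^2(\mathbf B_j)$.

**Lemma 2.** *For $|\Im k|\le\kappa$ and $i\neq j$,*
$$\|T_j\|\lesssim\langle k\rangle,\qquad\|G_{ji}\|\lesssim\min(L^{-1},|k|^{-1})\,\big|e^{ik|a_i-a_j|}\big| .$$

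*Proof.* By (1) and transposition, $1_{\mathbf B_j}R_j[\Delta,\chi_j]$ is uniformly bounded on $L^2$. Functions in its range solve the Helmholtz equation near $\operatorname{supp}\nabla\tilde\chi_j$, so one derivative there costs $\langle k\rangle$.

The bound with $L^{-1}$ is the Hilbert–Schmidt bound for the kernel $e^{ik|x-y|}/(4\pi|x-y|)$. For the other bound, write $R_0(k)=\frac ik\int_0^\infty e^{ikt}\cos(t\sqrt{-\Delta})\,dt$. By the Huygens principle, only times within $8$ of $|a_i-a_j|$ contribute to $G_{ji}$. ∎

Suppose that $u$ solves the Helmholtz equation in $B_3(a_j)$. The wave scattered by $K_j$ alone is
$$v=-\chi_ju-R_j[\Delta,\chi_j]u,$$
and it satisfies
$$T_ju=(\Delta+k^2)(\tilde\chi_jv)\ \text{ outside }K_j,\qquad(1-\tilde\chi_j)v=R_0T_ju. \tag{2}$$
The next formula is the version of [KS, Proposition 1] for $N$ obstacles.

**Proposition 1.** *Let $\Im k>0$ and assume that $1-\mathbb M(k)$ is invertible. For $f\in L^2_{\rm comp}$ put*
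$$f_j=1_{B_3(a_j)}f,\qquad g=f-\sum_jf_j+\sum_j[\Delta,\tilde\chi_j]R_jf_j,$$
$$\varphi=(1-\mathbb M)^{-1}(T_jR_0g)_j,\qquad u_j=R_0\Big(g+\sum_{i\ne j}\varphi_i\Big).$$
*Then*
$$Rf=R_0\Big(g+\sum_j\varphi_j\Big)+\sum_j\tilde\chi_j\big(R_jf_j-\chi_ju_j-R_j[\Delta,\chi_j]u_j\big). \tag{3}$$

*Proof.* Applying $-\Delta-k^2$ shows that $Rf=\sum_j\tilde\chi_jR_jf_j+Rg$. The function $g$ vanishes on each $B_3(a_j)$, so $u_j$ solves the Helmholtz equation there. Let $v_j$ be the wave that $K_j$ scatters from $u_j$.

Since $\varphi_j=T_ju_j$, identity (2) gives $(1-\tilde\chi_j)v_j=R_0\varphi_j$. Hence $R_0g+\sum_iv_i$ equals $u_j+v_j=0$ on $\Gamma_j$, and it is therefore $Rg$. Writing $v_j=R_0\varphi_j+\tilde\chi_jv_j$ gives (3). ∎

### 2.3. Behaviour of the multiple scattering terms on the real axis

For an itinerary $J$ let
$$G_J=G_{j_{n+1}j_n}T_{j_n}\cdots T_{j_1}G_{j_1j_0}.$$

**Proposition 2.** *For all real $k$ and all itineraries, $\|G_J(k)\|\le C^{n+1}\langle k\rangle^4L^6\,\Pi_J$.*

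This plays the role of the hyperbolic dispersion estimates of [I2, NZ]. Those are proved by propagating smooth wave fronts, which do not survive a tangency. We instead expand every leg in wave packets and take absolute values, as in the phase-space analysis of Fourier integral operators [CNR]. The ingredients are Lemma 3 and Propositions 3 and 4, which we combine in §2.3.4.

Until then $k\ge1$. The packets have width $w$ and angular aperture $\beta$, and their directions fill a cap of radius about $r$, where
$$w=(L/k)^{1/2},\qquad\beta=w/L=(kL)^{-1/2},\qquad r=L^{-1/2}+\beta^{1/2}.$$
Note that $kw\beta=1$ and $\beta\le k^{-1/3}\le w^{1/2}$.

#### 2.3.1. Decomposition of the free resolvent

Consider a leg from $a_i$ to $a_j$ with direction $e$. Identify $e^\perp$ with $\mathbb R^2$ and set $\omega(\xi)=\xi+\sqrt{1-|\xi|^2}\,e$. Let $\mathcal L$ be the set of oriented lines $\rho$ that pass through $a_i+b$ with direction $\omega_\rho=\omega(\xi_\rho)$, where
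$$\xi_\rho\in\beta\mathbb Z^2,\quad|\xi_\rho|\le4r,\qquad b\in w\mathbb Z^2,\quad|b|\le L .$$
Then $\#\mathcal L\lesssim(kL)^2$.

Fix a real $\zeta\in C_c^\infty((-1,1)^2)$ with $\sum_{p\in\mathbb Z^2}\zeta(\cdot-p)^2=1$. Fix also a real $\psi\in C_c^\infty(\{|\xi|<2\})$ equal to $1$ on the unit disc. Define
$$U_\rho(x)=\int e^{ik\omega(\xi)\cdot(x-a_i-b)}\,\zeta(\eta)\,\frac{\psi(\xi/r)}{(1-|\xi|^2)^{1/4}}\,d\eta,\qquad\xi=\xi_\rho+\beta\eta .$$

Let $q_\rho(x)\in e^\perp$ be the displacement of $x$ from $\rho$, measured parallel to $e^\perp$. This affine map is constant in the direction $\omega_\rho$, and $|q_\rho(x)|\approx\operatorname{dist}(x,\rho)$. By Taylor's formula the phase equals
$$k\omega_\rho\cdot(x-a_i-b)+\eta\cdot\frac{q_\rho(x)}w+\frac{(x-a_i)\cdot e}L\,h_\rho(\eta), \tag{4}$$
with $h_\rho$ bounded in $C^\infty$. Integration by parts in $\eta$ gives $|U_\rho(x)|\lesssim\langle\operatorname{dist}(x,\rho)/w\rangle^{-M}$ for $|x-a_i|\le2L$ and every $M$.

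**Lemma 3.** *We have $G_{ji}=G'_{ji}+G''_{ji}$, where $\|G''_{ji}\|\lesssim(kL)^{-8}$ and $G'_{ji}$ has kernel*
$$\frac{i}{32\pi^4L}\sum_{\rho\in\mathcal L}U_\rho(x)\overline{U_\rho(y)} .$$

*Proof.* Let $x\in\mathbf B_j$ and $y\in\mathbf B_i$. Since $L/w=(kL)^{1/2}$, including the lines with $|b|>L$ changes the sum by $O((kL)^{-\infty})$. By Parseval's identity in $b$, the completed sum is
$$4\pi^2\beta^{-2}\int e^{ik\omega\cdot(x-y)}\psi(\xi/r)^2\,d\omega,$$
an integral over the hemisphere around $e$.

Use polar coordinates about $(x-y)/|x-y|=e+O(1/L)$. The integral becomes $\int_{-1}^1e^{ik|x-y|\mu}H(\mu)\,d\mu$, where $H=2\pi$ near $1$, $H=0$ near $-1$, and $|H^{(p)}|\lesssim r^{-2p}$. Since $kLr^2\ge(kL)^{1/2}$, integration by parts gives the value
$$\frac{2\pi e^{ik|x-y|}}{ik|x-y|}+O((kL)^{-\infty}).\qquad∎$$

#### 2.3.2. Estimates for one scattering event

Consider a vertex at the obstacle $K_j$, and write $\Gamma=\Gamma_j$. For a line $\rho$ of the incoming leg and a line $\rho'$ of the outgoing leg, set
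$$I(\rho,\rho')=L^{-1}\int\overline{U_{\rho'}}\;T_jU_\rho\,dx .$$

An *event* is a triple $(y,\omega^-,\omega^+)\in\Gamma\times\mathbb S^2\times\mathbb S^2$. We use three kinds of sets of events, called *laws*:

- transmission, $\mathcal T=\{\omega^+=\omega^-\}$;
- scattering by a point $y_0\in\Gamma$, $\mathcal P(y_0)=\{y=y_0\}$;
- reflection, $\mathcal S(\lambda_0)=\{\nu(y)\cdot(\omega^++\omega^-)=0,\ \ \omega^+-\omega^-=\lambda\nu(y)\text{ for some }\lambda\ge\lambda_0\}$.

Positive $\lambda$ is ordinary reflection. Negative $\lambda$ describes a ray bent into the shadow, like a diffracted ray in Keller's theory [Ke].

Let $c_0\in(0,1]$. The *admissible* laws at a turning vertex are $\mathcal S(1/(2N))$ and the $\mathcal P(y_0)$. At any other vertex they are $\mathcal T$, $\mathcal S(-c_0/L)$ and the $\mathcal P(y_0)$. The *defect* of a pair of lines with respect to a law $\mathcal A$ is
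$$\operatorname{def}_{\mathcal A}(\rho,\rho')=1+\min_{(y,\omega^-,\omega^+)\in\mathcal A}\Big(\frac{\operatorname{dist}(y,\rho)+\operatorname{dist}(y,\rho')}w+\frac{|\omega^--\omega_\rho|+|\omega^+-\omega_{\rho'}|}\beta\Big).$$

**Proposition 3.** *Fix $c_0\in(0,1]$ and $M$. At each vertex there are finitely many admissible laws $\mathcal A$ and weights $\pi_{\mathcal A}\ge0$, with $\sum\pi_{\mathcal A}\lesssim1$, such that for all $\rho,\rho'$*
$$|I(\rho,\rho')|\lesssim\frac1{1+w+L|\omega_{\rho'}-\omega_\rho|}\sum_{\mathcal A}\pi_{\mathcal A}\operatorname{def}_{\mathcal A}(\rho,\rho')^{-M}.$$

The proof is in Appendix A. Rays bent into the shadow by an angle of order $1/L$ can focus on another obstacle, as in the Poisson spot. This is why $\lambda$ is bounded below by $-c_0/L$. The rays that are bent further are dominated by an average of point laws over the shadow boundary.

#### 2.3.3. Summation over paths

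A *path* along $J$ is a choice of a line $\rho_m$ from the set $\mathcal L$ of each leg.

**Proposition 4.** *There is $c_0\in(0,1]$ such that for every itinerary, all admissible laws $\mathcal A_1,\dots,\mathcal A_n$ at its vertices, and all $\rho_0,\rho_n$,*
$$\sum_{\rho_1,\dots,\rho_{n-1}}\ \prod_{m=1}^n\operatorname{def}_{\mathcal A_m}(\rho_{m-1},\rho_m)^{-13}\le C^n .$$

The proof uses the quadratic form $\delta x\cdot\delta\omega$, whose monotonicity underlies the theory of dispersing billiards [Si, LW]. We apply it to finite differences, so that the billiard map is never differentiated.

The symbol $\delta$ denotes a quantity minus its tilded counterpart. For unit vectors $\omega,\tilde\omega$ and any $x,\tilde x$,
$$\delta x\cdot\delta\omega=\delta(P_\omega x)\cdot\delta\omega+\tfrac12(x\cdot\omega+\tilde x\cdot\tilde\omega)|\delta\omega|^2 . \tag{5}$$
To an event on $\Gamma_j$ we attach the impact vectors $b^\pm=P_{\omega^\pm}(y-a_j)$.

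**Lemma 4.** *Take two events of one admissible law, and let $\varpi=|\delta\omega^-|+|\delta\omega^+|$. With constants independent of $c_0$:*

1. *$\delta b^+\cdot\delta\omega^+-\delta b^-\cdot\delta\omega^-\ge-C\varpi^2-Cc_0L^{-1}|\delta b^-|^2$;*
2. *$|\delta b^+|\lesssim|\delta b^-|+\varpi$;*
3. *$|\delta b^+|\lesssim\varpi$ if the vertex is turning.*

*Proof.* We have $\delta b^\pm=P_{\omega^\pm}\delta y+O(\varpi)$. By (5), the left side of item 1 equals $\delta y\cdot(\delta\omega^+-\delta\omega^-)+O(\varpi^2)$. This settles the laws $\mathcal T$ and $\mathcal P(y_0)$.

For a reflection law,
$$\delta y\cdot(\delta\omega^+-\delta\omega^-)=\lambda\,\nu\cdot(y-\tilde y)+\tilde\lambda\,\tilde\nu\cdot(\tilde y-y). \tag{6}$$
By strict convexity both scalar products on the right are $\approx|\delta y|^2$, and $|\delta\nu|\approx|\delta y|$.

Suppose that $\lambda,\tilde\lambda\ge0$. Then (6) is nonnegative, which gives item 1. Moreover $|\delta\lambda|\le|\delta(\lambda\nu)|\le\varpi$, so $\lambda|\delta y|\lesssim\varpi$. This gives item 3. It also gives item 2, because $\|P_{\omega^+}-P_{\omega^-}\|\le2\lambda$.

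Otherwise the vertex is not turning, and by symmetry we may assume $-c_0/L\le\lambda<0$. The vector $\varsigma=\omega^++\omega^-=2\omega^-+\lambda\nu$ satisfies $\delta\nu\cdot\varsigma=-\tilde\nu\cdot\delta\varsigma=O(\varpi)$. Hence $|\delta\nu\cdot\omega^-|\lesssim\varpi+|\delta y|/L$, and
$$|\delta y|^2\lesssim\delta y\cdot\delta\nu=(\delta y\cdot\omega^-)(\delta\nu\cdot\omega^-)+P_{\omega^-}\delta y\cdot\delta\nu\lesssim|\delta y|\big(\varpi+|\delta y|/L+|\delta b^-|\big).$$
Thus $|\delta y|\lesssim|\delta b^-|+\varpi$, which gives item 2. Item 1 follows because (6) is at least $-Cc_0L^{-1}|\delta y|^2$. ∎

*Proof of Proposition 4.* For each path and each vertex $m$, choose an event realizing the defect. Let $b_m(\rho)=P_{\omega_\rho}(x-a_{j_m})$, where $x$ is any point of $\rho$. The vector
$$\mathbf e_m=\Big(\frac{\omega^--\omega_{\rho_{m-1}}}\beta,\ \frac{\omega^+-\omega_{\rho_m}}\beta,\ \frac{b^--b_m(\rho_{m-1})}w,\ \frac{b^+-b_m(\rho_m)}w\Big)\in\mathbb R^{12}$$
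has length at most a constant times the defect. Sort the paths into classes according to the integer parts of $\mathbf e_1,\dots,\mathbf e_n$. Since $\sum_{\mathbf e\in\mathbb Z^{12}}\langle\mathbf e\rangle^{-13}<\infty$, it suffices to show that a class contains at most $C^n$ paths.

For two paths in one class put
$$p_m=\frac{\delta\omega_{\rho_m}}\beta,\qquad q_m^-=\frac{\delta b_m(\rho_{m-1})}w,\qquad q_m^+=\frac{\delta b_m(\rho_m)}w,$$
$$S=\sum_{m=1}^n\big(|p_m|^2+|q_m^-|^2+|q_m^+|^2\big).$$
The end lines are fixed, so $p_0=p_n=q_1^-=0$. Because the paths lie in one class, the differences of their events at $m$ satisfy
$$\delta\omega^-/\beta=p_{m-1}+O(1),\qquad\delta\omega^+/\beta=p_m+O(1),\qquad\delta b^\pm/w=q_m^\pm+O(1). \tag{7}$$

Along a leg, $b_{m+1}(\rho)-b_m(\rho)=-P_{\omega_\rho}(Ld_me_m)$. Apply (5) with $x=\tilde x=Ld_me_m$ and recall that $w=L\beta$. This gives
$$(q_{m+1}^--q_m^+)\cdot p_m\ge\tfrac12d_*|p_m|^2,\qquad|q_{m+1}^--q_m^+|\le2|p_m| . \tag{8}$$

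Start at the last turning vertex before $m$, or at the first vertex if there is none. By Lemma 1 this is at most $N$ steps back. Items 2 and 3 of Lemma 4, with (7) and (8), give $|q_m^\pm|\lesssim1+\sum_{m-N\le l\le m}|p_l|$. Hence
$$S\lesssim n+\sum_m|p_m|^2 .$$

Now sum the first inequality of (8), rearrange, and use item 1 of Lemma 4 divided by $w\beta$, together with (7):
$$\tfrac12d_*\sum_m|p_m|^2\le\sum_{m=1}^n\big(q_m^-\cdot p_{m-1}-q_m^+\cdot p_m\big)\lesssim(c_0+L^{-1})S+(nS)^{1/2}+n .$$
None of these constants depends on $c_0$. For $c_0$ small and $L$ large we conclude that $S\le Cn$.

Fix one path of the class as the tilded one. Directions in $\mathcal L$ are $\beta$-separated, and parallel lines are $w/2$-separated. Hence at most $C\langle\mu\rangle^4$ lines $\rho_m$ satisfy $|p_m|+|q_m^+|\le\mu$. The class therefore has at most
$$e^{Cn}\prod_{m=1}^{n-1}\sum_{\rho_m}e^{-|p_m|^2-|q_m^+|^2}\le (C')^n$$
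elements. ∎

#### 2.3.4. Proof of Proposition 2

For $|k|\le1$ the claim follows from Lemma 2 and $\Pi_J\ge(3L)^{-n}$. By complex conjugation it remains to treat $k\ge1$.

Let $G_J'$ be the product obtained by replacing every $G$ by $G'$. Since $|U_\rho|\lesssim1$ and $\#\mathcal L\lesssim(kL)^2$,
$$\|G_J'\|\le C^{n+1}(kL)^4\sup_{\rho_0,\rho_n}\sum_{\rho_1,\dots,\rho_{n-1}}\prod_{m=1}^n|I(\rho_{m-1},\rho_m)| .$$
Apply Proposition 3 with $M=17$ and the $c_0$ of Proposition 4. The weights have bounded sum, so at a cost $C^n$ we may fix one law at each vertex. Denote the resulting defects by $\operatorname{def}_m$.

Put $X_m=1+L|\omega_{\rho_m}-e_m|/(1+w)$. By the triangle inequality,
$$1+L\theta_m\le\big(1+w+L|\omega_{\rho_m}-\omega_{\rho_{m-1}}|\big)X_{m-1}X_m .$$
We have $X_0,X_n\lesssim L$. For $0<m<n$,
$$L|\omega_{\rho_m}-e_m|\lesssim\operatorname{dist}(a_{j_m},\rho_m)+\operatorname{dist}(a_{j_{m+1}},\rho_m)\le2+w(\operatorname{def}_m+\operatorname{def}_{m+1}),$$
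so $X_m\lesssim\operatorname{def}_m\operatorname{def}_{m+1}$. Each path therefore contributes at most $C^nL^2\,\Pi_J\prod_m\operatorname{def}_m^{-13}$. Proposition 4 gives
$$\|G_J'\|\le C^{n+1}k^4L^6\,\Pi_J .$$

Finally, expand $G_J$ into $2^{n+1}$ terms using $G=G'+G''$. In each term, the factors $G''$ separate blocks of the kind just estimated. Each $G''$ creates at most one additional block, which costs $k^4L^6$. It is adjacent to at most two operators $T$, each of norm $\lesssim kL(1+L\theta_m)^{-1}$. Both costs are absorbed by $\|G''\|\lesssim(kL)^{-8}$. ∎

### 2.4. Proof of Theorem 1

The function
$$F_J(k)=(k+2i)^{-4}e^{-ikL\Lambda_J}G_J(k)$$
is holomorphic on $|\Im k|\le\kappa$, and its norm there is at most $C^{n+1}$ by Lemma 2. On the real axis its norm is at most $C^{n+1}L^6\Pi_J$ by Proposition 2. The three lines theorem gives
$$\|F_J(k)\|\le C^{n+1}L^6\,\Pi_J^{\,1-|\Im k|/\kappa}.$$

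We only need $|\Im k|\le(\log L)/(d_*L)$, which is a very small part of the strip. In that range, for large $L$,
$$\Pi_J^{-|\Im k|/\kappa}\le(3L)^{n|\Im k|/\kappa}\le2^n .$$
Thus the wide strip of [KS] lets us leave the real axis at the cost of a constant per vertex.

Let $C_0\ge1$ and $|\Im k|\le\varepsilon\gamma_\varepsilon$. Then
$$|e^{ikL\Lambda_J}|\le(L/C_0)^{\Lambda_J/D}\le L^{\Lambda_J/D}C_0^{-d_*(n+1)}.$$
The operator $\mathbb M^{n+1}$ is a sum of at most $N^{n+2}$ terms $T_{j_{n+1}}G_J$. By Lemma 1,
$$\|\mathbb M^{n+1}\|\lesssim\big(CC_0^{-d_*}\big)^{n+1}\langle k\rangle^5L^7,$$
with $C$ independent of $C_0$. Choose $C_0$ so that $CC_0^{-d_*}\le1/2$, and then $\varepsilon_0$ so small that $\gamma_\varepsilon\ge1$. Then $(1-\mathbb M)^{-1}$ is holomorphic on the strip $|\Im k|\le\varepsilon\gamma_\varepsilon$, with norm $\lesssim\langle k\rangle^5L^7$. Doubling $C_0$ ensures that this includes the boundary lines.

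Formula (3) therefore continues to this strip. On $B_{RL}$, the operator $R_0(k)$ has norm at most $C_RL^{2+2R/d_*}$, by its explicit kernel. Together with (1) and Lemma 2, this proves (a) for $|\Re s|\le\gamma_\varepsilon$. For $\Re s\ge\gamma_\varepsilon$, (a) follows from the spectral theorem.

For (b), put $\boldsymbol f=(f_1,f_2)=(1-\mathbb B)^{10}\boldsymbol u_0$, which is supported in $B_R$. As in [B1, KS],
$$(u,\partial_tu)(t)=\frac1{2\pi i}\int_{\Re s=1/2}\frac{e^{st}}{(1-s)^{10}}\,(s-\mathbb B)^{-1}\boldsymbol f\,ds .$$
Here $(s-\mathbb B)^{-1}\boldsymbol f=(v,sv-f_1)$ with $v=\mathcal R^\varepsilon(s)(sf_1+f_2)$. Apply (a) on $B_{R+1}$, and test the equation for $v$ against $\chi^2\bar v$, where $\chi\in C_c^\infty(B_{R+1})$ equals $1$ on $B_R$. This bounds the $H^1\times L^2$ norm of the pair on $B_R$ by $C_R\varepsilon^{-A_R}\langle s\rangle^8\|\boldsymbol f\|_V$, after enlarging the constants. Moving the contour to $\Re s=-\gamma_\varepsilon$ proves (b). ∎

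## 3. Optimality of the decay rate

The obstruction to faster decay is a non-oscillating mode of the kind studied by Lax and Phillips [LP].

**Theorem 2.** *There are $C_1,\varepsilon_1>0$, depending only on the $\Omega_j$ and $d_*$, such that for $0<\varepsilon<\varepsilon_1$ there is a real resonance $s_0$ with*
$$-\frac1D\log\frac{C_1}\varepsilon\le s_0<0 .$$

*Proof.* Let $\mathsf V(s)$ be the single-layer potential on $\Gamma^\varepsilon$ with kernel $e^{-s|x-y|}/(4\pi|x-y|)$, and let $\mathsf S(s)$ be its trace. For real $s$, $\mathsf S(s)$ defines a symmetric form on $H^{-1/2}(\Gamma^\varepsilon)$. It is a compact perturbation of the coercive form $\mathsf S(0)$ and depends continuously on $s$. Hence
$$\mathfrak m(s)=\inf_{\mu\ne0}\frac{(\mathsf S(s)\mu,\mu)}{(\mathsf S(0)\mu,\mu)}$$
is continuous, $\mathfrak m(0)=1$, and the infimum is attained whenever it is less than $1$.

Choose $i,j$ with $|\mathbf c_i-\mathbf c_j|=D$. Let $\mu$ be the difference of the normalized surface measures of these two obstacles, and take $s=-D^{-1}\log(C_1/\varepsilon)$. For small $\varepsilon$ we have $\varepsilon|s|\le1$, so
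$$(\mathsf S(s)\mu,\mu)\le C/\varepsilon-ce^{|s|D}=(C-cC_1)/\varepsilon,$$
with $C,c>0$ independent of $C_1$. This is negative for large $C_1$. Thus $\mathfrak m(s_0)=0$ for some $s_0\in(s,0)$, and $\mathsf S(s_0)\mu_0=0$ for some $\mu_0\ne0$. By ellipticity $\mu_0$ is smooth.

Let $\mathcal E$ be a continuous extension operator from $C^\infty(\Gamma^\varepsilon)$ to $C_c^\infty(B_2)$. For $\Re s>0$, and hence by continuation,
$$\mathsf V(s)\mu_0=\mathcal E\mathsf S(s)\mu_0-\mathcal R^\varepsilon(s)(s^2-\Delta)\mathcal E\mathsf S(s)\mu_0\quad\text{in }\Omega^{\varepsilon,c}.$$
If $1_{B_2}\mathcal R^\varepsilon1_{B_2}$ were holomorphic at $s_0$, then $\mathsf V(s_0)\mu_0$ would vanish in $B_2\cap\Omega^{\varepsilon,c}$. It also vanishes inside the obstacles, since its trace is zero and $s_0^2>0$. The jump relation would then give $\mu_0=0$, a contradiction. ∎

**The answer to the question in the title.** By Theorems 1 and 2, uniformly in the positions of the obstacles,
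$$\inf\{-\Re s:\ s\text{ is a resonance}\}=\frac1D\log\frac1\varepsilon+O(1).$$
Estimate (b) cannot hold with a rate larger than $|s_0|$, since the Laplace transform would then exclude the pole $s_0$. Eclipses and tangencies affect only the bounded term.

## 4. Discussion and possible extensions

We have removed the no-eclipse condition from Ikawa's theorem for obstacles that are small or, equivalently after dilation, far apart at comparable distances. We do not treat every configuration that satisfies his pressure condition. That would require control of the constant $C$ in Proposition 2, which we have not tracked. For the same reason $N$ is fixed.

Dimension three enters the sharp rate through Case 2 of Appendix A. There the amplitude of the rays bent into the shadow compensates for the number of packets along the shadow boundary, which is a curve. In higher dimensions this count fails at intermediate frequencies, and we do not know whether aligned obstacles change the leading term of the rate.

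## Appendix A. Proof of Proposition 3

We write $I(\rho,\rho')$ as an oscillatory integral over $\Gamma$ in §A.1, prepare the integrations by parts in §A.2, and conclude in §A.3.

Constants may depend on $c_0$. The exponent $M$ can be taken as large as we wish and may decrease from line to line. We write $\omega=\omega_\rho$, $\omega'=\omega_{\rho'}$ and
$$z=\omega'-\omega,\qquad t(y)=\nu(y)\cdot\omega,\qquad\alpha=k^{-1/3}+|t|,$$
$$W(y)=1+\frac{\operatorname{dist}(y,\rho)+\operatorname{dist}(y,\rho')}w .$$
Note that $W(y_0)=\operatorname{def}_{\mathcal P(y_0)}(\rho,\rho')$.

### A.1. Representation formula

Write the normal derivative on $\Gamma$ of the total Dirichlet field generated by a plane wave $e^{ik\vartheta\cdot x}$ as $ke^{ik\vartheta\cdot y}F(\vartheta,y,k)$. We use the following result.

**Theorem** (Melrose and Taylor [MT, §9]). *On compact subsets of $\{\nu\cdot\vartheta<0\}\subset\mathbb S^2\times\Gamma$, $F$ is bounded in $C^\infty$ as $k\to\infty$. On compact subsets of $\{\nu\cdot\vartheta>0\}$ it is $O(k^{-\infty})$ in $C^\infty$. Near $\{\nu\cdot\vartheta=0\}$,*
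$$F\sim\sum_{p,q\ge0}k^{-\frac13-\frac{2p}3-q}\,b_{pq}(\vartheta,y)\,\Psi^{(p)}\big(-k^{1/3}(\nu\cdot\vartheta)Z_0(\vartheta,y)\big).$$
*The functions $b_{pq}$ and $Z_0>0$ are smooth, $|\Psi^{(p)}(x)|\lesssim\langle x\rangle^{1-p}$, and each $\Psi^{(p)}$ decreases rapidly as $x\to-\infty$. Sufficiently long partial sums approximate $F$ to any order in $k$, with any given number of derivatives.*

Treat $\nu\cdot\vartheta$ as an independent variable in a long partial sum. For any given $M$ and all $k\geq1$ this gives $F=f(\nu(y)\cdot\vartheta,\vartheta,y)$, where
$$|\partial_t^p\partial_{\vartheta,y}^\gamma f|\lesssim(k^{-1/3}+|t|)^{1-p}\langle k^{1/3}t_+\rangle^{-M},\qquad|t|\le2,\quad p+|\gamma|\le M, \tag{9}$$
and $t_+=\max(t,0)$.

Let $v$ be the wave scattered from $U_\rho$. By (2) and Green's formula outside and inside $K_j$,
$$\int\overline{U_{\rho'}}\,T_jU_\rho=-\int_\Gamma\big(\overline{U_{\rho'}}\,\partial_\nu v+U_\rho\,\partial_\nu\overline{U_{\rho'}}\big)=-\int_\Gamma\overline{U_{\rho'}}\;\partial_\nu(v+U_\rho).$$
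Insert the plane wave expansions of $U_\rho$ and $U_{\rho'}$, and use (4) and $k/L=w^{-2}$. We obtain
$$|I|=w^{-2}\Big|\int_\Gamma e^{i\Phi}B\,d\Gamma\Big|,\qquad\Phi=-kz\cdot y,\qquad B(y)=\mathfrak B\Big(t(y),y,\frac{q_\rho(y)}w,\frac{q_{\rho'}(y)}w\Big).$$

Here $\mathfrak B(t,y,Q,Q')$ is an integral of $e^{i(\eta\cdot Q-\eta'\cdot Q')}$ over $(\eta,\eta')$. Its amplitude is a compactly supported function, bounded in $C^\infty$, multiplied by $f(t+\nu(y)\cdot(\omega(\xi)-\omega),\omega(\xi),y)$. The shift of $t$ and all its derivatives are $O(\beta)=O(k^{-1/3})$. So (9) and integration by parts in $\eta,\eta'$ give
$$|\partial_t^p\partial^\gamma_{y,Q,Q'}\mathfrak B|\lesssim(k^{-1/3}+|t|)^{1-p}\langle k^{1/3}t_+\rangle^{-M}(1+|Q|+|Q'|)^{-M}.$$

Call a finite family $X$ of vector fields on part of $\Gamma$ *tame* if all $X$-derivatives of positive order of $y$, $q_\rho/w$ and $q_{\rho'}/w$ are $O(1)$, and those of $t$ are $O(\alpha)$. For a tame family the chain rule gives
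$$|X^\gamma B|\lesssim B^*:=\alpha\,\langle k^{1/3}t_+\rangle^{-M}W^{-M}. \tag{10}$$

### A.2. Auxiliary estimates near a shadow boundary

For a unit vector $\hat e$, let $\Sigma(\hat e)=\{y\in\Gamma:\nu\cdot\hat e=0\}$. Let $Y(v)$ parametrize the convex curve $P_{\hat e}\Sigma(\hat e)$ by arc length, and let $\nu_0(v)$ be its outer normal.

The distance from $P_{\hat e}y$ to this curve vanishes on $\Sigma(\hat e)$ to exactly second order, because $\Gamma$ is positively curved. It is therefore the square of a smooth function $u$. We obtain coordinates $y=y(u,v)$ on a strip $|\nu\cdot\hat e|\le c$, uniformly in $\hat e$, such that
$$P_{\hat e}y=Y(v)-u^2\nu_0(v),\qquad\nu(y(0,v))=\nu_0(v),\qquad(\nu\cdot\hat e)/u\text{ is smooth and positive}. \tag{11}$$

**Lemma 5.** *If $w$ is small, then $\int_\Gamma\alpha W^{-3}\,d\Gamma\lesssim w^2$.*

*Proof.* Where $|t|\ge w^{1/2}$ we have $\alpha\le2|t|$, and $|t|$ is the Jacobian of the two-to-one map $P_\omega|_\Gamma$. This part is $\lesssim\int_{\mathbb R^2}\langle x/w\rangle^{-3}dx\lesssim w^2$. On the rest, use (11) with $\hat e=\omega$. There $\alpha\lesssim w^{1/2}$, $|u|\lesssim w^{1/2}$, and $\int W^{-3}dv\lesssim w$ for each $u$. ∎

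When $|z|$ is small, set
$$\bar\omega=\frac{\omega+\omega'}{|\omega+\omega'|},\qquad\tau=\nu\cdot\bar\omega,$$
and let $(u,v)$ be the coordinates (11) for $\hat e=\bar\omega$. Then $|t-\tau|\le|z|$ and $z\perp\bar\omega$. Consequently
$$|\partial_v\Phi|\approx k|z\cdot Y'(v)|,\qquad|\partial_u\Phi|=2k|u||z\cdot\nu_0(v)| . \tag{12}$$

Let $\ell\lesssim\min(1,w)$. We use two tame families.

- **(F1)** $\ell$ times a bounded family of smooth vector fields is tame wherever $\alpha\gtrsim\ell$.
- **(F2)** $\ell\partial_v$ is tame on the whole strip if $\ell|z|\lesssim k^{-1/3}$. Indeed $\partial_v^p\tau=O(|\tau|)$ by (11), so $\partial_v^pt=O(|t|+|z|)$.

Suppose in addition that $k|z|\ell^2\le1$. Then the $X$-derivatives of $\Phi$ of order at least two are bounded. Integrating by parts with the operator $(1-iX\Phi\cdot X)/(1+|X\Phi|^2)$ and using (10) gives
$$\Big|\int_\Gamma e^{i\Phi}\phi B\,d\Gamma\Big|\lesssim\int_{\operatorname{supp}\phi}B^*\langle X\Phi\rangle^{-M}d\Gamma \tag{13}$$
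for any cut-off $\phi$ with bounded $X$-derivatives, supported where $X$ is tame.

Below, $\chi\in C_c^\infty((-2,2))$ equals $1$ on $[-1,1]$.

### A.3. Proof of the bound

Fix a small constant $w_0\le c_0^{1/2}$. We distinguish three cases, the first two of which share a preliminary step.

**Localization when $w\ge w_0$ or $L|z|\ge c_0$.** Let $\ell=\min(1,(k|z|)^{-1/2})$. Then $\ell\lesssim w$ and
$$(\ell/w)^2=\min\big(w^{-2},(L|z|)^{-1}\big)\lesssim(1+w+L|z|)^{-1}. \tag{14}$$
Define $y_\pm\in\Gamma$ by $\nu(y_\pm)=\pm z/|z|$, arbitrarily if $z=0$. We claim that
$$|I|\lesssim I_++I_-,\qquad I_\pm=w^{-2}\int_\Gamma B^*\langle|y-y_\pm|/\ell\rangle^{-M}d\Gamma . \tag{15}$$

This is trivial if $\ell$ is bounded below, so let $\ell$ be small. Then $\ell|\nabla_\Gamma\Phi|\approx\min_\pm|y-y_\pm|/\ell$. If $\ell\le k^{-1/3}$, the claim follows from (13) with (F1) on all of $\Gamma$.

If $\ell>k^{-1/3}$, then $|z|<k^{-1/3}<\ell$, and we split the integral with $\phi=\chi(\tau/(2\ell))$. On $\operatorname{supp}(1-\phi)$ we have $|t|\ge\ell$, and (F1) applies. On $\operatorname{supp}\phi$ we use (F2). By (12), $\ell|\partial_v\Phi|\approx\min_\pm|y(0,v)-y_\pm|/\ell$, while $|y-y(0,v)|\lesssim\ell$. This proves (15).

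Since $W(y_\pm)\lesssim W(y)\langle|y-y_\pm|/\ell\rangle$, it follows that
$$I_\pm\lesssim(\ell/w)^2\,W(y_\pm)^{-M}. \tag{16}$$

**Case 1: $w\ge w_0$.** All values of $W$ on $\Gamma$ are comparable. Hence (14)–(16) prove the proposition with a single law $\mathcal P(y_0)$.

**Case 2: $w<w_0$ and $L|z|\ge c_0$.** The event $(y_+,\omega,\omega')$ is a reflection with $\lambda=|z|$. At a turning vertex, $|z|\ge1/N-Cr\ge1/(2N)$. So in all cases the event belongs to the admissible reflection law, whose defect is then at most $W(y_+)$. Thus (16) is the required bound for $I_+$.

For $I_-$ we need to gain a factor $w$. Put $Z=k^{1/3}|z|$ and $\varrho=\langle|y-y_-|/\ell\rangle$. Here $k|z|\geq1$, so $\ell=k^{-1/3}Z^{-1/2}$. Since $t(y_-)=|z|/2$, we have $t(y)=|z|/2+O(\ell\varrho)$. Therefore
$$\alpha\lesssim\ell\varrho\langle Z\rangle^{3/2},\qquad\langle Z\rangle\lesssim\varrho\,\langle k^{1/3}t_+\rangle .$$
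Inserting these bounds in (15) and using $\ell\lesssim w$ gives
$$I_-\lesssim(\ell/w)^2\;w\,\langle Z\rangle^{-M}W(y_-)^{-M}. \tag{17}$$

Let $e$ be the direction of the incoming leg. The quantities $|\nu(y_-)\cdot e|$, $|\omega-e|$ and $|\omega'-e|$ are all $\lesssim|z|+r$. By (11) with $\hat e=e$, there is $y_0\in\Sigma(e)$ with
$$|y_--y_0|\lesssim|z|+r,\qquad|P_e(y_--y_0)|\lesssim(|z|+r)^2 .$$
This is also true, trivially, if $y_-$ lies outside the coordinate strip. Replacing $y_-$ by $y_0$ thus changes the distances to $\rho$ and $\rho'$ by $O(|z|^2+r^2)$.

In the present case $r^2\lesssim1/L$, and
$$\frac{|z|^2}w\le Z^2,\qquad\frac1{Lw}=\Big(\frac{k^{1/3}}L\Big)^{3/2}\lesssim Z^{3/2}.$$
Hence $W(y_0)\lesssim\langle Z\rangle^2W(y_-)$.

Let $\mathcal Y$ be a $w$-net of the curve $\Sigma(e)$ with $\#\mathcal Y\lesssim1/w$. It does not depend on $\rho,\rho'$. By (17),
$$I_-\lesssim(\ell/w)^2\sum_{y\in\mathcal Y}w\operatorname{def}_{\mathcal P(y)}(\rho,\rho')^{-M}.$$
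The weights $w$ have bounded sum, as required.

**Case 3: $w<w_0$ and $L|z|<c_0$.** The vertex is not turning, and the prefactor in Proposition 3 is $\approx1$. Put $\sigma=w^{1/2}+2|z|$ and split the integral with $\phi=\chi(\tau/\sigma)$.

*Away from the shadow boundary.* On $\operatorname{supp}(1-\phi)$ we have $|\tau|\ge\sigma$ and $\alpha\approx|\tau|$. On each sheet $\pm\tau>0$, use the coordinate $x=P_{\bar\omega}y$. Then $dx=|\tau|\,d\Gamma$, and the phase $\Phi=-kz\cdot x$ is linear. In an orthonormal basis $f_1,f_2$ of $\bar\omega^\perp$,
$$X_l:=w\partial_{x_l}=\frac w\tau\big(\tau f_l-(\nu\cdot f_l)\bar\omega\big).$$

Let $\mathscr C$ be the class of polynomials in $\sigma/\tau$ whose coefficients are bounded in $C^\infty(\Gamma)$. Since $w\le\sigma^2$, the $X_l$ preserve $\mathscr C$, and $X_lt,\,X_l\tau\in\tau\mathscr C$. The linear parts of $q_\rho$ and $q_{\rho'}$ send $\bar\omega$ to vectors of length $O(|z|)=O(\sigma)$. Hence $X_lq_\rho/w$ and $X_lq_{\rho'}/w$ also lie in $\mathscr C$.

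The family $X$ is therefore tame, and $|X^\gamma((1-\phi)B/|\tau|)|\lesssim W^{-M}$. By integration by parts in $x$, this part of $I$ is
$$\lesssim\langle|z|/\beta\rangle^{-M}w^{-2}\int_\Gamma\alpha W^{-M}d\Gamma\lesssim\operatorname{def}_{\mathcal T}(\rho,\rho')^{-M+3}.$$
The last step uses Lemma 5 and the bound $\operatorname{def}_{\mathcal T}\le W(y)+|z|/\beta$, valid for every $y\in\Gamma$.

*Near the shadow boundary.* On $\operatorname{supp}\phi$ we have $|u|\lesssim w^{1/2}+|z|$. We apply (13) with $\ell=w$, which is allowed because $k|z|w^2=L|z|\le1$.

If $|z|\le w^{1/2}$, take $X=\{w\partial_v\}$. It is tame by (F2), since $w|z|\le\beta$. In this subcase $u^2+|u||z|\lesssim w$.

If $|z|>w^{1/2}$, then $w\le L^{-2}$. Hence $k=Lw^{-2}\le w^{-5/2}$ and $\alpha\ge k^{-1/3}\ge w$. So $X=\{w\partial_u,w\partial_v\}$ is tame by (F1). In this subcase $u^2\lesssim|u||z|$, and (12) gives $|X\Phi|\gtrsim(|z\cdot Y'|+|u||z|)/\beta$.

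In both subcases,
$$\frac{|z\cdot Y'(v)|}\beta+\frac{u^2+|u||z|}w\lesssim\langle X\Phi\rangle . \tag{18}$$

Given $y=y(u,v)\in\operatorname{supp}\phi$, consider the event with base point $y(0,v)$ and directions
$$\omega^\pm=\sqrt{1-\lambda^2/4}\;\bar\omega\pm\tfrac12\lambda\nu_0(v),\qquad\lambda=z\cdot\nu_0(v).$$
It belongs to $\mathcal S(-c_0/L)$, because $|\lambda|\le|z|<c_0/L$. Its directions differ from $\omega$ and $\omega'$ by $O(|z\cdot Y'(v)|)$. By (11), replacing $y$ by $y(0,v)$ changes the distances to $\rho$ and $\rho'$ by $O(u^2+|u||z|)$. So (18) gives
$$\operatorname{def}_{\mathcal S(-c_0/L)}(\rho,\rho')\lesssim W(y)\langle X\Phi(y)\rangle\qquad\text{on }\operatorname{supp}\phi .$$
By (13) and Lemma 5, this part of $I$ is $\lesssim\operatorname{def}_{\mathcal S(-c_0/L)}(\rho,\rho')^{-M+3}$. This completes the proof of Proposition 3. ∎
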